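\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
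\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Art}{\mathbf{Art}_{\C}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HOM}{\operatorname{\mathcal H}\!om}
\newcommand{\END}{\operatorname{\mathcal E}\!nd}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\At}{\operatorname{At}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\contr}{\mathbin{\lrcorner}}

\begin{document}

\title{On the algebraicity of deformations of pairs (manifold, coherent sheaf)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kuranishi space of a pair $(X,\sF)$ is algebraic, and of finite type over $\Z$ up to a smooth factor, whenever $\sF$ is a coherent sheaf on a compact K\"ahler manifold $X$ whose rational quotient has dimension at most two. No polarisation is required to deform. This settles a question of Vakil for all uniruled threefolds, and its analogue for all pairs on K\"ahler surfaces.
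\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact complex manifold and $\sF$ a coherent sheaf on it. The functor $\Def_{(X,\sF)}$ of infinitesimal deformations of the pair has a hull $R_{(X,\sF)}$, the completed local ring of the Kuranishi space; for $\sF=0$ this is the Kuranishi space of $X$. When $X$ is projective, Iacono and Manetti \cite{IM} found a DG-Lie algebra controlling this functor, and extended to it the smoothness criterion of Mukai and Artamkin \cite{Arta,Mukai}. Here we ask which singularities can appear when the pair is obstructed.

Say that a complete local $\C$-algebra is \emph{arithmetic} if, after adjoining some power series variables, it is the completed local ring of $W\otimes\C$ at a complex point, for a scheme $W$ of finite type over $\Z$. The theory of Hilbert and Quot schemes gives the following classical fact, cf.\ \cite{Artin69}.

\begin{theorem}[Grothendieck, Artin]\label{thm.classical}
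If an ample line bundle on $X$ extends to the formal semiuniversal deformation of $(X,\sF)$, then $R_{(X,\sF)}$ is arithmetic.
\end{theorem}

Conversely, by Vakil's Murphy's law, every arithmetic singularity occurs up to a smooth factor, already for surfaces and $\sF=0$ \cite{Vakil}.

The hypothesis of Theorem~\ref{thm.classical} fails as soon as $X$ is a K3 or abelian surface and $\sF=\Oh_X$. In such a situation the Kuranishi family contains non-algebraic manifolds, and its base is a priori just an analytic germ. Since Whitney \cite{Whitney} it is known that analytic germs need not be algebraic. Vakil asked in \cite[first arXiv version, Section 1]{Vakil} whether a complex projective manifold can have a deformation space which is not equivalent to one of finite type over $\Z$.

We answer this question in a class of manifolds of arbitrary dimension. Recall that the rational quotient of a compact K\"ahler manifold is the base of its maximal rationally connected fibration \cite{Campana}.

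\begin{theorem}\label{thm.main}
Let $X$ be a compact K\"ahler manifold whose rational quotient has dimension at most $2$, and let $\sF$ be any coherent sheaf on $X$. Then:
\begin{enumerate}
\item the hull $R_{(X,\sF)}$ is arithmetic;
\item the Kuranishi space of $(X,\sF)$, with its possibly non-reduced structure, is isomorphic to a germ of a scheme of finite type over $\C$.
\end{enumerate}
\end{theorem}

\begin{corollary}
The conclusions of Theorem~\ref{thm.main} hold for every coherent sheaf on a compact K\"ahler surface or on a uniruled compact K\"ahler threefold. In particular, they hold for the Kuranishi space of every uniruled projective threefold.
\end{corollary}

Together with \cite{Vakil}, this identifies the singularities of these deformation problems, up to smooth factors, with the arithmetic ones. The question remains open for general manifolds with rational quotient of dimension at least $3$.

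The proof rests on a criterion which is valid for every analytic germ (Theorem~\ref{thm.criterion}): a germ is arithmetic if the derivations of the field $\C$ extend to the completed local rings at all nearby points. For a projective pair, such an extension exists because a scheme can be pulled back along any ring homomorphism. Thus, even when $X$ is projective, the work is concentrated on its non-projective neighbours, to which a derivation of $\C$ cannot be applied directly.

If the rational quotient has algebraic dimension $0$, we describe a deformation of the pair by algebraic data near finitely many points, glued by a torsor under a Tannakian group. As in the Mukai--Artamkin theorem, Serre duality shows that the obstructions to gluing are detected by characters of the group; they disappear when the surface is allowed to move. If the algebraic dimension is $1$, we reglue the pair along its elliptic fibration, and obtain a projective pair with the same deformation functor.

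The closest algebraisation results are those of Artin and Elkik \cite{Artin69,Elkik}, which require an effective formal deformation or a smoothness hypothesis, such as an isolated singularity. The use of derivations of the ground field to detect fields of definition is classical, see \cite{Buium}. The regluing and the density argument of Section~\ref{sec.one} go back to Kodaira \cite{Kodaira} and Buchdahl \cite{Buchdahl}. Verbitsky \cite{Verbitsky} proved, by twistor methods, the related fact that coherent sheaves on general K3 surfaces and tori do not detect the complex structure.

Section~\ref{sec.criterion} contains the criterion, and Section~\ref{sec.twist} translates it into a property of pairs. In Section~\ref{sec.tensor} we encode a pair by tensors on its rational quotient. The two non-projective cases occupy Sections~\ref{sec.zero} and~\ref{sec.one}, and the proof of Theorem~\ref{thm.main} is completed in Section~\ref{sec.end}.

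\bigskip
\section{Derivations of the ground field and analytic singularities}\label{sec.criterion}

\begin{definition}
A complete noetherian local $\C$-algebra $R$ with residue field $\C$ is arithmetic if
$R[[y_1,\ldots,y_m]]\cong\widehat{\Oh}_{W\otimes\C,w}$
for some $m$, some scheme $W$ of finite type over $\Q$ (equivalently, over $\Z$) and some $w\in W(\C)$.
\end{definition}

\begin{lemma}\label{lem.algebraic}
An arithmetic ring is the completed local ring of a scheme of finite type over $\C$.
\end{lemma}

\begin{proof}
Choose $y_j'\in\Oh_{W\otimes\C,w}$ congruent to $y_j$ modulo the square of the maximal ideal. Then $y_j\mapsto y_j'$ is an $R$-automorphism of $R[[y]]$, and so $R\cong\widehat{\Oh}_{W\otimes\C,w}/(y')$.
\end{proof}

Let $x=(x_1,\ldots,x_n)$ and $\partial_i=\partial/\partial x_i$. Given $f=(f_1,\ldots,f_r)\in\C[[x]]^r$, we set
\[ J(f)=(f_1,\ldots,f_r)\,\C[[x]]^r+\sum_i\C[[x]]\,\partial_if\;\subset\;\C[[x]]^r.\]
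A derivation $\delta\in\Der_{\Q}(\C,\C)$ acts on power series coefficientwise. If $f$ is convergent, then $f_z$ denotes its Taylor expansion at a point $z$.

\begin{theorem}\label{thm.criterion}
Let $f\in\C\{x\}^r$ with $f(0)=0$. Assume that $\delta(f_z)\in J(f_z)$ for every $\delta\in\Der_\Q(\C,\C)$ and every zero $z$ of $f$ close to the origin. Then $\C[[x]]/(f)$ is arithmetic.
\end{theorem}

\begin{proof}
Put $\Lambda=\C\{x\}$ and $\Omega=\Omega_{\Lambda/\Q[x]}$, the module of abstract K\"ahler differentials. The morphism $\Q[x]\to\Lambda$ is regular. By Popescu's theorem \cite{Popescu}, $\Lambda$ is therefore a filtered colimit of smooth $\Q[x]$-algebras, and in particular $\Omega$ is flat. Let
\[ M=\Lambda^r\Big/\Big((f)\Lambda^r+\sum_i\Lambda\,\partial_if\Big),\]
and let $o\in M\otimes_\Lambda\Omega$ be the class of $df\in\Omega^r$.

\smallskip
\emph{Step 1: $o=0$.}
Let $\p$ be an associated prime of $M$ and $\K$ the fraction field of $\Lambda/\p$. Consider the Taylor homomorphism
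\[ \tau\colon\Lambda\to\K[[u_1,\ldots,u_n]],\qquad \tau(h)=\sum_\alpha\overline{\partial^\alpha h}\;\frac{u^\alpha}{\alpha!}.\]
The germ $V(\p)$ is generically smooth, so the gradient map
\begin{equation}\label{equ.jacobian}
(\p/\p^2)\otimes\K\to\K^n
\end{equation}
is injective. Hence $\tau$ sends a regular system of parameters of $\Lambda_\p$ to part of one of $\K[[u]]$, and $\Lambda_\p\to\K[[u]]$ is faithfully flat. Consequently, every $\Lambda_\p$-module $N$ of finite length embeds in $N\otimes P_\p$, where $P_\p=\K[u]/(u)^k$ and $k$ is large. By primary decomposition, $M$ embeds in $\bigoplus_\p M\otimes P_\p$ for large $k$. Since $\Omega$ is flat, it suffices to fix $\p$, write $P=P_\p$, and prove that $o$ vanishes in $(M\otimes P)\otimes_P(P\otimes\Omega)$.

Let $d^\sharp\colon P\to P\otimes_\K\Omega_{\K/\Q}$ be the coefficientwise differential. The formula
\[ \Psi(dh)=d^\sharp\tau(h)-\sum_i\tau(\partial_ih)\otimes d\bar x_i\]
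defines a $P$-linear map $\Psi\colon P\otimes\Omega\to P\otimes_\K\Omega_{\K/\Q}$. We claim that $\Psi$ is injective modulo $(u)$. Indeed, $dh\mapsto dh-\sum\partial_ih\,dx_i$ identifies $\K\otimes\Omega$ with the kernel of the gradient map $\K\otimes\Omega_{\Lambda/\Q}\to\K^n$. The kernel of $\K\otimes\Omega_{\Lambda/\Q}\to\Omega_{\K/\Q}$ is the image of $(\p/\p^2)\otimes\K$. These two kernels meet trivially, because \eqref{equ.jacobian} is injective, and the claim follows. Flat modules over the Artin ring $P$ are free, so $\Psi$ is split injective.

As $\tau(\partial_if)$ vanishes in $M\otimes P$, it remains to prove that
\begin{equation}\label{equ.generic}
d^\sharp\tau(f)=0\quad\text{in}\quad(M\otimes P)\otimes_\K\Omega_{\K/\Q}.
\end{equation}
Let $\K_0\subset\K$ be the field generated over $\Q$ by the $\overline{\partial^\alpha f_j}$ with $|\alpha|\le k$. The presentation of $M\otimes P$ has coefficients in $\K_0$. Thus $M\otimes P=M_0\otimes_{\K_0}\K$, and the element \eqref{equ.generic} comes from $M_0\otimes_{\K_0}\Omega_{\K_0/\Q}$.

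Since $\K_0$ is countable, evaluation at a very general point $z$ of a small irreducible representative of $V(\p)$ embeds $\K_0$ in $\C$. This embedding carries the $k$-jet of $\tau(f)$ to that of $f_z$. By hypothesis, the image of our element in $M_0\otimes_{\K_0}\Omega_{\C/\Q}$ is killed by every linear form on $\Omega_{\C/\Q}$, and so it is zero. The map $\C\otimes_{\K_0}\Omega_{\K_0/\Q}\to\Omega_{\C/\Q}$ is injective, and \eqref{equ.generic} follows.

\smallskip
\emph{Step 2: construction of the model.}
By Step 1, there are a smooth $\Q[x]$-algebra $B_0$ with a morphism $\phi_0\colon B_0\to\Lambda$, liftings $F,G_i\in B_0^r$ of $f,\partial_if$, and forms $\omega_i$, such that
\begin{equation}\label{equ.relation}
dF\equiv\sum_iG_i\,\omega_i\pmod{(F)}\qquad\text{in }\Omega_{B_0/\Q[x]}^r .
\end{equation}
The module $\Omega_{B_0/\Q}$ is finitely presented. Hence $\phi_0$ factors through a smooth $\Q[x]$-algebra $B$ for which there are derivations $D_i\colon B_0\to B$ lifting $\partial_i\phi_0$, with $D_ix_j=\delta_{ij}$ and $D_iF=G_i$.

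Let $w$ be the complex point $B\to\Lambda\to\C$. The completion of $B\otimes\C$ at $w$ is $\C[[x,y]]$, and we choose the coordinates $y$ in the kernel of the retraction onto $\C[[x]]$ induced by $B\to\Lambda$. Then $\partial/\partial x_i-D_i$ is a $\Q[x]$-derivation of $B_0$ with values in the ideal $(y)$. Contracting \eqref{equ.relation} with it, we get
\[ \frac{\partial F}{\partial x_i}-G_i\in\sum_l(y)\,G_l+(F)\,\C[[x,y]]^r.\]
By Nakayama's lemma, the vectors $G_i$ and the vectors $\partial F/\partial x_i$ span the same module modulo $(F)$. Contracting \eqref{equ.relation} with $\partial/\partial y_j$ shows that this module contains $\partial F/\partial y_j$.

Thus $\C[[x,y]]/(F)$ has $\C$-derivations $\xi_j$ with $\xi_j(y_l)=\delta_{jl}$. By Zariski's lemma \cite[Lemma 4]{Zariski}, it is a power series ring in $y$ over $\C[[x,y]]/(F,y)=\C[[x]]/(f)$. We may take $W=\Spec B/(F)$.
\end{proof}

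\bigskip
\section{Twistable pairs}\label{sec.twist}

Let $\Art$ be the category of Artin local $\C$-algebras with residue field $\C$. A deformation $(X_A,\sF_A)$ of $(X,\sF)$ over $A\in\Art$ consists of a flat deformation of the complex manifold $X$ and an $A$-flat coherent sheaf on it extending $\sF$. If $X$ is projective, then by GAGA this gives the functor $\Def_{(X,\sF)}$ of \cite{IM}, and $X_A$ may be regarded as a scheme.

For compact $X$, the pair is the central fibre of an analytic family of pairs which is formally versal \emph{at every point} of its base $Z$. Indeed, let $\mathcal X\to T$ be the Kuranishi family of $X$. Regarded as a sheaf with compact support on $\mathcal X$, the sheaf $\sF$ has a semiuniversal deformation over a germ $T'$ \cite{ST}. Both families are versal at all nearby points \cite{Bingener}. We take for $Z\subset T\times T'$ the closed subspace over which the sheaf is annihilated by the ideal of $\mathcal X\subset\mathcal X\times T$.

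For $A\in\Art$ and $\delta\in\Der_\Q(\C,\C)$, let $A_\delta\in\Art$ be the ring $A[\eps]$, $\eps^2=0$, with the $\C$-algebra structure
\[ \C\to A[\eps],\qquad c\mapsto c+\delta(c)\eps.\]
The projection $A_\delta\to A$ is $\C$-linear, whereas the inclusion $A\to A_\delta$ is only a ring homomorphism. For an $A$-scheme $Y$, we denote by $Y_\delta$ its base change along this inclusion, and similarly for sheaves and group schemes.

\begin{definition}
The pair $(X,\sF)$ is \emph{twistable} if $\Def_{(X,\sF)}(A_\delta)\to\Def_{(X,\sF)}(A)$ is surjective for every $A$ and every $\delta$.
\end{definition}

\begin{lemma}\label{lem.projective}
If $X$ is projective, then $(X,\sF)$ is twistable.
\end{lemma}

\begin{proof}
The pair $((X_A)_\delta,(\sF_A)_\delta)$ is flat over $A_\delta$ and restricts to $(X_A,\sF_A)$.
\end{proof}

\begin{proposition}\label{prop.reduction}
Let $X$ be compact. If $(X,\sF)$ and all its sufficiently small deformations are twistable, then $R_{(X,\sF)}$ is arithmetic.
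\end{proposition}

\begin{proof}
Let $f$ be a system of equations for the base $Z$ above. Fix $z\in Z$, and put $R=\C[[x]]/(f_z)$ and $A=R/\m^k$. By twistability and formal versality at $z$, the projection $R\to A$ lifts to a morphism of $\C$-algebras $R\to A_\delta$. Its $\eps$-component is a derivation $R\to A$ extending $\delta$. On $\C[[x]]$ this derivation has the form $\delta+\sum\xi_i\partial_i$, and it kills $f_z$. Hence $\delta(f_z)\in J(f_z)+(x)^k\C[[x]]^r$ for every $k$, that is, $\delta(f_z)\in J(f_z)$.

By Theorem~\ref{thm.criterion}, the ring $\widehat\Oh_{Z,0}$ is arithmetic. It is a power series ring over $R_{(X,\sF)}$.
\end{proof}

Base change along $A\to A_\delta$ is not available for analytic spaces. Locally, it has the following substitute.

\begin{lemma}\label{lem.local}
Let $\Lambda$ be a convergent power series ring. Every finite commutative diagram of schemes of finite type over $A\otimes_\C\Lambda$, and of coherent sheaves on them, extends to a diagram over $A_\delta\otimes_\C\Lambda$ whose objects are flat over $\C[\eps]$. Any part of the diagram which is pulled back from $A$ may be extended by $Y\mapsto Y_\delta$.
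\end{lemma}

\begin{proof}
Write $A=A_0\otimes_k\C$, where $k\subset\C$ is a finitely generated field, so large that the part pulled back from $A$ is defined over $A_0$. By Popescu's theorem, the diagram descends to $A_0\otimes_kB$, for a smooth $k$-algebra $B$ with a morphism $\phi\colon B\to\Lambda$. Enlarging $B$, we also descend, on finitely many affine charts, presentations of all the rings and modules together with generators of their first syzygies.

By smoothness, $\delta|_k$ extends to a derivation $D\colon B\to\Lambda$. We pull the diagram back along $\phi-\eps D\colon B\to\Lambda[\eps]$. The result is flat over $\C[\eps]$, because all the syzygies lift. Finally, $a\otimes c\mapsto a(c+\delta(c)\eps)$ is an isomorphism of $\C[\eps]$-algebras
\[ A_0\otimes_{k,\,1-\eps\delta}\C[\eps]\cong A_\delta,\]
which restricts on $A_0$ to the inclusion $A_0\subset A\subset A_\delta$.
\end{proof}

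By the local flatness criterion, the objects that were flat over $A$ become flat over $A_\delta$.

\bigskip
\section{Rationally connected fibrations and tensors}\label{sec.tensor}

Let $g\colon X\to B$ be a surjective morphism with rationally connected general fibre. We assume that $X$ is a compact K\"ahler manifold, and that $B$ is normal, of dimension at most $2$, with rational singularities.

\begin{lemma}\label{lem.polarisation}
We have $Rg_*\Oh_X=\Oh_B$, and $R^1g_*\Oh_X^*$ has a global section $\lambda$ which is locally represented by $g$-ample line bundles $L_\alpha$. If $B$ is smooth, then there is a $g$-ample line bundle on $X$.
\end{lemma}

\begin{proof}
The first assertion is \cite[Theorem 7.1]{Kollar}; the torsion freeness of the sheaves $R^ig_*\omega_X$, on which it depends, holds in the K\"ahler case by \cite{Takegoshi}. It follows that $R^1g_*\Oh_X^*=R^2g_*\Z$.

Let $\lambda$ be the image of a class $\kappa\in H^2(X,\Z)$ whose $(1,1)$-component is K\"ahler. Let $V$ be an irreducible subvariety of a fibre and $\widetilde V$ a K\"ahler resolution. The map $H^2(X,\Oh_X)\to H^2(\widetilde V,\Oh_{\widetilde V})$ factors through a stalk of $R^2g_*\Oh_X=0$. So $\kappa$ and $\kappa^{1,1}$ have the same pull-back to $\widetilde V$, which is integral, nef and big. Hence the fibres are Moishezon, and the $L_\alpha$ are ample on them by the Nakai--Moishezon criterion.

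Replacing $\lambda$ by a multiple, we may assume that the rank $r$ of $Rg_*L_\alpha$ is positive. If $B$ is smooth, then the automorphisms of $L_\alpha$, which are units on the base, act trivially on $L_\alpha^r\otimes g^*(\det Rg_*L_\alpha)^{-1}$. These line bundles therefore glue.
\end{proof}

Fix a coherent sheaf $\sF$ on $X$. Replace $\lambda$ by a multiple, so that $r>0$ and
\[R^ig_*L_\alpha^k=R^ig_*(\sF\otimes L_\alpha^k)=0\qquad\text{for all } i,k>0.\]
Let $B^\circ$ be a dense Zariski open subset of the smooth locus of $B$ over which $X$ and $\sF$ are flat.

Let $(X_A,\sF_A)$ be a deformation of the restriction of $(X,\sF)$ to $g^{-1}(O)$, where $O\subset B$ is open. By Lemma~\ref{lem.polarisation}, the ringed space $B_A=(O,g_*\Oh_{X_A})$ is a deformation of $O$, and $\lambda$ lifts uniquely. If the line bundles $\sL_\alpha$ represent the lifting, then over $O\cap B^\circ$ the line bundle
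\[ \sL=\sL_\alpha^r\otimes g^*(\det g_*\sL_\alpha)^{-1}\]
is canonically independent of $\alpha$ and of the choice of $\sL_\alpha$. The graded algebra and the graded module
\[ \sR=\bigoplus_{k\ge0}g_*\sL^k,\qquad \sN=\bigoplus_{k>0}g_*(\sF_A\otimes\sL^k)\]
have locally free components, and their formation commutes with base change in $A$. They have generators and relations in degrees at most $m$, for an integer $m$ independent of the deformation. For $A=\C$ this follows from the compactness of $B$, and in general from flatness.

Put $\sE_A=\bigoplus_{k\le m}(\sR_k\oplus\sN_k)$. The unit, the projections onto the summands and the products form a section $s_A$ of
\[ W(\sE_A)=\sE_A\oplus\END(\sE_A)\oplus\HOM(\sE_A\otimes\sE_A,\sE_A).\]
We write $\sE$ for $\sE_\C$. The construction has the following properties.
\begin{enumerate}
\item[(T1)] The triple $(B_A,\sE_A,s_A)$ is functorial for isomorphisms of deformations, for restriction and for base change. Over $O\cap B^\circ$, the pair $(X_A,\sF_A)$ is recovered functorially from it, by taking $\operatorname{Proj}$.
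\item[(T2)] Near any $p\in O$, the pair $(X_A,\sF_A)$ comes from a projective scheme with a coherent sheaf over $\Spec\Oh_{B_A,p}$, by relative GAGA. The data $(\sE_A,s_A)$ and the identification in (T1) are algebraic over the open subscheme corresponding to $B^\circ$.
\item[(T3)] If $B$ is smooth, then $\sE$ extends to a coherent sheaf on $B$, because $\sL$ extends to $X$.
\end{enumerate}

\begin{lemma}\label{lem.trichotomy}
Let $X$ be a compact K\"ahler manifold whose rational quotient has dimension at most $2$. Then its small deformations have the same property, and one of the following holds:
\begin{enumerate}
\item $X$ is projective;
\item there is a morphism $g\colon X\to B$ as above, where $B$ is a surface without curves, which is either a torus or the contraction of all the curves of a K3 surface;
\item the rational quotient is a meromorphic map $X\dashrightarrow S$ to a K\"ahler surface of algebraic dimension $1$, with algebraic reduction $f\colon S\to C$. The induced map $X\to C$ is holomorphic, and so is $X\dashrightarrow S$ outside finitely many of its fibres.
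\end{enumerate}
\end{lemma}

\begin{proof}
A very free rational curve in a general fibre of the rational quotient is free in $X$, and the restriction of $\Theta_X$ to it has at most two trivial summands. Such a curve persists in small deformations, which are K\"ahler. Its deformations through a very general point sweep out a subset of codimension at most $2$. This proves the first assertion.

Let $S$ be a smooth K\"ahler model of the quotient, and resolve $X\dashrightarrow S$ by blow-ups with smooth centres, $\widetilde X\to X$. If $S$ is projective, then so is $\widetilde X$, by Lemma~\ref{lem.polarisation}. Then $X$ is K\"ahler and Moishezon, hence projective.

Otherwise we use the classification of surfaces \cite{BHPV}. If $a(S)=0$, then $S$ is bimeromorphic to a surface $B$ as in (2), which has at most rational double points. If $a(S)=1$, then $f$ is an elliptic fibration and all the curves of $S$ are vertical. The fibres of $\widetilde X\to X$ are rationally chain connected. So they are contracted by the map to $B$ in the first case. In the second case they are contracted by the map to $C$, and also by the map to $S$ away from the singular fibres of $f$.
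\end{proof}

\bigskip
\section{Quotients of algebraic dimension zero}\label{sec.zero}

In this section $X$ is as in Lemma~\ref{lem.trichotomy}(2), and we fix a deformation $(X_A,\sF_A)$. If $B$ is a torus, then $B_A$ is a torus over $A$, and we replace it by $B_A/\pm1$. We also replace $(\sE_A,s_A)$ by its direct image, away from the branch points; the pair is still recovered from these data, and (T2) still holds.

We may therefore assume that $B$ is a normal surface without curves, with trivial dualising sheaf, whose minimal resolution $\widetilde B$ is a K3 surface. Every proper analytic subset of $B$ is finite. Let $\Sigma$ be a non-empty finite set containing $B\setminus B^\circ$, which we enlarge when needed. Put $U=B\setminus\Sigma$, and let $U_A\subset B_A$ be the corresponding open subspace.

\subsection*{Moderate bundles and torsors}
A \emph{moderate} vector bundle on $U_A$ is a holomorphic vector bundle, together with an identification near each $p\in\Sigma$ with an algebraic bundle on the punctured spectrum of $\Oh_{B_A,p}$. Moderate torsors under a linear algebraic group are defined in the same way. These are the bundles and torsors on $U_A$, regarded as a relative scheme over the ringed space $B_A$ \cite{Hakim}. By (T2), the bundle $\sE_A$ is moderate.

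Extensions and deformations of moderate objects are governed in the usual way by the cohomology $H^*_m$ of this relative scheme. For a moderate bundle $E$ with coherent extension $\overline E$, there is an exact sequence
\[ \cdots\to\bigoplus_{p\in\Sigma}H^i_{\m_p}(\overline E_p)\to H^i(B,\overline E)\to H^i_m(U,E)\to\bigoplus_{p\in\Sigma}H^{i+1}_{\m_p}(\overline E_p)\to\cdots.\]
Let $E$ be a moderate bundle on $U$. By Hartogs' theorem, $H^0_m(U,E)=H^0(U,E)$. For $i=2$, the dual of the first arrow is the map sending a morphism $\overline E\to\Oh_B$ to its completions at the points of $\Sigma$. This map is injective, and so
\begin{equation}\label{equ.h2}
H^2_m(U,E)=0.
\end{equation}

As $\Sigma$ grows, the moderate bundles on $U$ form the quotient of the category of coherent sheaves on $B$ by the sheaves of finite length. This is a rigid abelian tensor category in which the endomorphisms of the unit are the scalars. It has a fibre functor over the field of meromorphic germs at any point. By \cite{Deligne}, the subquotients of the tensor constructions on finitely many objects form the category of representations of a linear algebraic group $G$. The equivalence is given by a meromorphic reduction to $G$ of the frame bundle of a generator. This reduction is holomorphic outside a proper analytic subset, hence outside a finite set.

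We call the resulting moderate $G$-torsors $P_0$ on $U$ \emph{Tannakian}. They satisfy
\begin{equation}\label{equ.invariants}
H^0(U,P_0\times^GV)=V^G
\end{equation}
for every representation $V$. Adding objects to the list gives a Tannakian torsor $Q_0\to P_0$, under a group which surjects onto $G$.

\begin{lemma}\label{lem.torsor}
After enlarging $\Sigma$, there exist a moderate $G$-torsor $P$ on $U_A$ with Tannakian closed fibre, and a projective $A$-scheme $Y$ with a $G$-action and an equivariant coherent sheaf $\sM$, such that
\begin{equation}\label{equ.bundle}
(X_A,\sF_A)|_{g^{-1}(U)}\cong P\times^G(Y,\sM).
\end{equation}
Both $Y$ and $\sM$ are $A$-flat, and the isomorphism is algebraic near $\Sigma$.
\end{lemma}

\begin{proof}
For a moderate $G$-torsor $P$, let $\Oh(P)=P\times^G\C[G]$, a union of moderate bundles. We first prove, by induction on the length of $A$, that for every moderate bundle $E$ on $U_A$ there is such a $P$, with Tannakian closed fibre, for which $E\otimes\Oh(P)$ is a free $\Oh(P)$-module. For $A=\C$ this is the construction above.

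Let $A\to\overline A$ be a surjection with kernel of length one, and let $\overline P$ be a torsor that works over $\overline A$. By \eqref{equ.h2}, it lifts to a moderate torsor $P$ over $A$. The obstruction to lifting a basis consists of finitely many classes in $H^1_m(U,\Oh(P_0))$. Each of them is represented by a moderate extension of $\Oh_U$ by a subbundle of finite rank of $\Oh(P_0)$.

Let $Q_0\to P_0$ be the Tannakian torsor, with group $\widetilde G$, obtained by adding these extensions to the list. The classes vanish in $H^1_m(U,\Oh(Q_0))$, since $H^1(\widetilde G,\C[\widetilde G])=0$. We now apply \eqref{equ.h2} to the bundle associated with the Lie algebra of $\ker(\widetilde G\to G)$. It shows that $Q_0$ lifts, step by step, to a moderate torsor $Q$ over $A$ inducing $P$. The basis lifts over $Q$, and the induction is complete.

Take $E=\sE_A$. By \eqref{equ.invariants} we have $H^0_m(U,\Oh(P_0))=\C$. Hence $H^0_m(U,\Oh(P))$ contains $A$ and has length at most that of $A$, so it equals $A$. Therefore $V=H^0_m(U,\sE_A\otimes\Oh(P))$ is a free $A$-module with a $G$-action, $\sE_A=P\times^GV$, and $s_A$ comes from an invariant element of $W(V)$. This element presents a graded $A$-algebra and a graded module, which define $(Y,\sM)$. Now (T1) and (T2) give \eqref{equ.bundle}, and flatness follows from that of $X_A$ and $\sF_A$.
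\end{proof}

\subsection*{Vanishing of the obstructions}
The Atiyah bundle $\At(P_0)$ of invariant vector fields on $P_0$ is an extension of $\Theta_U$ by $P_0\times^G\g$, where $\g$ is the Lie algebra of $G$.

\begin{lemma}\label{lem.vanishing}
If $P_0$ is Tannakian, then $H^2_c(U,\At(P_0))=0$.
\end{lemma}

\begin{proof}
The group in question is the $H^2$ on $B$ of any coherent extension of $\At(P_0)$. By Serre duality, it is dual to the space of $G$-invariant holomorphic $1$-forms on $P_0$. Let $\theta$ be such a form. By \eqref{equ.invariants}, its vertical part is a constant $\chi\in(\g^\vee)^G$. Thus $\theta$ descends to $P_0/[G,G]$, and we can write
\[ \chi=\sum_ia_i\,d\chi_i+d\psi,\qquad a_i\in\C.\]
Here the $\chi_i$ form a basis of the characters of $G$ modulo torsion, and $\psi\colon G\to\mathbb G_a$ is a homomorphism.

The form $d\theta$ is invariant and horizontal. So it is the pull-back of $c\sigma$, where $\sigma$ is the symplectic form of $\widetilde B$ and $c\in\C$. Let $L_i=P_0\times^G\chi_i$; these line bundles extend to $\widetilde B$. Writing $\theta$ in local trivialisations, we find
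\[ c\,[\sigma]=\pm2\pi\sqrt{-1}\,\sum_ia_i\,c_1(L_i)\qquad\text{in }H^2(U,\C).\]
The kernel of $H^2(\widetilde B,\C)\to H^2(U,\C)$ is spanned by the exceptional curves, and $[\sigma]$ is not of type $(1,1)$. Hence $c=0$.

The classes $c_1(L_i)$ are linearly independent in $H^2(U,\Q)$. Otherwise some non-trivial product of powers of the $L_i$ would extend to the line bundle of an exceptional divisor. It would then be trivial on $U$, contradicting \eqref{equ.invariants}. Hence every $a_i$ vanishes.

The exceptional curves have independent classes, so $H^1(U,\C)=0$. If $\psi\ne0$, then $\theta$ is a flat connection on the $\mathbb G_a$-torsor $\psi_*P_0$, which therefore has a section. This contradicts \eqref{equ.invariants} for the two-dimensional unipotent representation defined by $\psi$. Thus $\theta$ is a closed holomorphic $1$-form on $U$. It is exact, and it vanishes because holomorphic functions on $U$ are constant.
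\end{proof}

\begin{proposition}\label{prop.zero}
In case (2) of Lemma~\ref{lem.trichotomy}, every pair $(X,\sF)$ is twistable.
\end{proposition}

\begin{proof}
Fix $\delta$, and take $P,Y,\sM$ as in Lemma~\ref{lem.torsor}. The smooth $A_\delta$-group scheme $G'=(G\otimes_\C A)_\delta$ acts on $(Y_\delta,\sM_\delta)$.

For $p\in\Sigma$, the ring $\Oh_{B_A,p}$ is a quotient of $A\otimes\Lambda$, for a convergent power series ring $\Lambda$. We apply Lemma~\ref{lem.local} to the diagram formed by its spectrum, the pair $(X_A,\sF_A)$ over it, the torsor $P$ over the punctured spectrum, and the equivariant isomorphism
\[P\times_A(Y,\sM)\cong P\times_{U_A}(X_A,\sF_A).\]
After analytification, we obtain an extension of $(X_A,\sF_A)\to B_A$ to $A_\delta$ over a neighbourhood $O$ of $\Sigma$. Over $O\setminus\Sigma$ it has the form $P'_O\times^{G'}(Y_\delta,\sM_\delta)$, where $P'_O$ is a $G'$-torsor extending $P$.

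Consider the extensions $(U',P')$ of $(U_A,P)$ to $A_\delta$, with $P'$ a $G'$-torsor, which agree near $\Sigma$ with the one just constructed. They exist locally, they are locally isomorphic, and their automorphisms are the sections of the relative Atiyah bundle $\At(P)$ vanishing near $\Sigma$. So the obstruction to a global extension lies in $H^2_c(U,\At(P))$. This group is zero by Lemma~\ref{lem.vanishing}, since $\At(P)$ is an iterated extension of copies of $\At(P_0)$.

Gluing $P'\times^{G'}(Y_\delta,\sM_\delta)$ to the extension over $O$ gives the required deformation over $A_\delta$.
\end{proof}

\bigskip
\section{Quotients of algebraic dimension one}\label{sec.one}

Now let $X$ and $f\colon S\to C$ be as in Lemma~\ref{lem.trichotomy}(3). A subscript $W\subset C$ denotes the part lying over $W$. Choose a K\"ahler resolution $\widetilde X\to S$ of $X\dashrightarrow S$ which modifies only finitely many fibres over $C$. Applying Section~\ref{sec.tensor} to it and to the pull-back of $\sF$, we obtain by (T3) a coherent sheaf $\sE$ on $S$.

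We denote by $U$ the complement in $C$ of a non-empty finite set, which we enlarge when needed. In particular, we assume that $\widetilde X_U=X_U$, that $f$ is smooth over $U$, and that $X$ and $\sF$ are flat over $S_U$.

\subsection*{A family of compact tori}
Every line bundle $L$ on $S$ has degree $0$ on the fibres. Otherwise $\pm c_1(L)$ plus a large multiple of a fibre would have positive square, and $S$ would be projective.

The morphism $f$ is projective locally over $C$. So the relative Harder--Narasimhan filtration of $\sE$ modulo torsion exists locally over $C$ \cite[Section 2.3]{HL}, and by uniqueness its saturated terms glue. All of them have degree $0$ on the fibres. After shrinking $U$, every restriction $\sE_c$, $c\in U$, is therefore semistable of degree $0$. By Atiyah's classification, it is invariant under translations.

Let $G_c$ be the connected algebraic group of automorphisms of $(S_c,\sE_c)$ covering translations. By Rosenlicht's decomposition \cite{Brion}, it has a connected central subgroup $G_c^{\rm ant}$ which surjects onto the group of translations and acts trivially on every finite-dimensional algebraic representation.

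Let $\sD(S,\sE)$ be the sheaf of derivations of the pair \cite{IM}, and $\sD_C(S,\sE)$ the subsheaf of those linear over $\Oh_C$. Let $\z$ be the centre of the coherent Lie algebra $f_*\sD_C(S,\sE)$, and $\sC$ the centre of the coherent associative algebra $f_*\END(\sE)$. We shrink $U$ so that all these sheaves on $C$, as well as $R^if_*\sD(S,\sE)$ and $R^if_*W(\sE)$, are locally free and compatible with restriction to fibres. We may also assume that $(\Spec\sC)_{\rm red}$ is \'etale over $U$. Since $G_c^{\rm ant}$ is central, we have on $U$ an exact sequence
\[ 0\to\sC\to\z\to f_*\Theta_{S/C}\to0.\]

Sections of $\z$ integrate to automorphisms of the pair, because the fibres are compact. Let $\Gamma_0$, $\Gamma_1$ and $H$ be the kernels of the exponential map on the three terms. Then $H$ is the period lattice. The sheaf $\Gamma_0$ is the local system with local basis $2\pi\sqrt{-1}\,e$, where $e$ runs over the primitive idempotents of $\sC$. Units of $\sC$ have local logarithms, so there is an exact sequence of local systems
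\[ 0\to\Gamma_0\to\Gamma_1\to H\to0.\]

Over a disc $\Delta\subset U$, the compact torus $\Gamma_{1,\R}/\Gamma_1$ acts holomorphically on $(S_\Delta,\sE)$. On the fibre over $c$, it is the maximal compact subgroup of the connected centre of $G_c$. It acts $\Oh_\Delta$-linearly on the vector bundles $R^if_*W(\sE)$, with finitely many weights, which are locally constant.

Let $\Gamma\subset\Gamma_1$ be the common kernel of these weights; it is a local system on $U$. The torus $K=\Gamma_\R/\Gamma$ contains the maximal compact subgroup of $G_c^{\rm ant}$, which surjects onto the translations. Hence
\begin{equation}\label{equ.onto}
\Gamma_\R\to H_\R\quad\text{is surjective.}
\end{equation}
Since $K$ fixes every section of $W(\sE)$ over $S_\Delta$, it acts on $(X_\Delta,\sF)$, by (T1).

\begin{lemma}\label{lem.action}
The action of $K$ extends canonically to every infinitesimal deformation of $(X_\Delta,\sF)$. The extension is compatible with isomorphisms of deformations, with base change, and with restriction to smaller discs.
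\end{lemma}

\begin{proof}
The sheaf $\sD(S,\sE)$ has an invariant filtration with quotients $\END(\sE)$, $\Theta_{S/C}$ and $f^*\Theta_C$. The torus $K$ acts trivially on all their direct images. Being compact, it acts trivially on
\[H^i(S_\Delta,\sD(S,\sE))=H^0(\Delta,R^if_*\sD(S,\sE)).\]
These spaces are Hausdorff. So, if $L=A^{0,*}(S_\Delta,\sD(S,\sE))$ is the Dolbeault DG-Lie algebra, averaging over $K$ shows that $L^K\subset L$ is a quasi-isomorphism.

By \cite[Theorem 2.4]{GM}, this inclusion induces an equivalence between the groupoids of Maurer--Cartan elements over every $A\in\Art$. The groupoid of $L$ is that of the deformations of $(S_\Delta,\sE)$. Thus every deformation is isomorphic to one defined by an invariant element, and every isomorphism between two of these is equivariant. This gives a canonical action of $K$ on every deformation $(S_A,\sE_A)$ of $(S_\Delta,\sE)$, with the stated compatibilities.

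The space $H^0(S_\Delta,W(\sE_A))$ has a finite invariant filtration whose quotients embed in $H^0(S_\Delta,W(\sE))$. Hence $K$ acts trivially on it. In particular $s_A$ is invariant, and the lemma follows from (T1).
\end{proof}

\subsection*{Regluing}
Choose a finite open cover $\{W_\alpha\}$ of $C$ such that every point of $C\setminus U$ has a neighbourhood meeting only one $W_\alpha$. We take it so fine that there is a real vector space $V$ of \v{C}ech cocycles $b=(b_{\alpha\beta})$, with values in $\Gamma_\R$, which maps isomorphically onto $H^1_c(U,\Gamma_\R)$.

Regluing by the automorphisms $\exp(b_{\alpha\beta})$ produces a surface $S_b$ and a pair $(X_b,\sF_b)$. The vector fields involved commute, so the construction gives holomorphic families over $V\otimes\C$.

\begin{lemma}\label{lem.same}
For every $b\in V$, we have $\Def_{(X_b,\sF_b)}\cong\Def_{(X,\sF)}$.
\end{lemma}

\begin{proof}
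By Lemma~\ref{lem.action}, the automorphisms $\exp(b_{\alpha\beta})$ extend functorially to every deformation of $(X,\sF)$, and they still form a cocycle. Regluing by them defines a natural transformation. The pair $(X_b,\sF_b)$ is isomorphic to $(X,\sF)$ over every $W_\alpha$, and $K$ is commutative. So Lemma~\ref{lem.action} also applies to the deformations of $(X_b,\sF_b)$, and regluing by $-b$ gives the inverse.
\end{proof}

A holomorphic $2$-form $\sigma$ on $S$ defines a holomorphic $1$-form $\iota_\sigma$ on $U$ with values in $H_\C^\vee$, by the rule $v\contr\sigma=f^*\iota_\sigma(v)$ for local sections $v$ of $H$.

\begin{lemma}\label{lem.nonzero}
If $\sigma\ne0$, then the class of $\Re\iota_\sigma$ in $H^1(U,\Gamma_\R^\vee)$ is non-zero.
\end{lemma}

\begin{proof}
Suppose that $\Re\iota_\sigma=d\varphi$, for a smooth section $\varphi$ of $\Gamma_\R^\vee$. The restriction of $\varphi$ to $\Gamma_\R\cap\Gamma_{0,\R}$ is flat. Since $\Gamma_0$ has finite monodromy, this restriction extends to a flat section of $\Gamma_{0,\R}^\vee$. It therefore has the form
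\[ \xi\mapsto\sum_er_e\,\frac{\Tr(e\xi)}{2\pi\sqrt{-1}},\qquad r_e\in\R,\]
where $e$ runs over the primitive idempotents of $\sC(U)$. These correspond to the connected components of $\Spec\sC$ over $U$, so they are meromorphic on $C$. Hence the line bundles $L_e=\det(e\sE)$ extend from $S_U$ to $S$.

By averaging, choose on $L_e|_{S_U}$ a unitary connection $\nabla$ which is invariant under the local actions of $K$. A local section $\xi$ of $\Gamma_\R$ acts on $L_e$ as $\nabla_\xi+2\pi\sqrt{-1}\,\mu_e(\xi)$. The real function $\mu_e(\xi)$ is invariant, so by \eqref{equ.onto} it is a function on the base. Invariance of $\nabla$ gives $\xi\contr c_e=d\mu_e(\xi)$, where $c_e$ is the first Chern form, with the appropriate sign. On $\Gamma_\R\cap\Gamma_{0,\R}$ we have $\mu_e(\xi)=\Tr(e\xi)/2\pi\sqrt{-1}$.

Thus $\psi=\varphi-\sum r_e\mu_e$ is a section of $H_\R^\vee$. The closed invariant real form
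\[ \gamma=\Re\sigma-\sum_er_ec_e\]
satisfies $v\contr\gamma=d\psi(v)$ for all local sections $v$ of $H_\R$.

Locally over $U$, the map $S_U\to U$ is a principal $H_\R/H$-bundle. Choose on it a global connection form $\vartheta$, with values in $H_\R$. Then $\gamma+d\langle\psi,\vartheta\rangle$ is invariant and horizontal, so it comes from $U$. It is exact, because $U$ is not compact. Hence $\gamma$ is exact on $S_U$.

It follows that $[\Re\sigma]\in H^2(S,\R)$ is a linear combination of first Chern classes and of classes of components of fibres. It is then of type $(1,1)$, which forces $\sigma=0$.
\end{proof}

\begin{proposition}\label{prop.one}
In case (3) of Lemma~\ref{lem.trichotomy}, for every $\sF$ there are arbitrarily small deformations $(X_b,\sF_b)$ of $(X,\sF)$ such that $X_b$ is projective and $\Def_{(X_b,\sF_b)}\cong\Def_{(X,\sF)}$. In particular, $(X,\sF)$ is twistable.
\end{proposition}

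\begin{proof}
Let $\omega$ be a K\"ahler form on $S$. Represent $b\in V$ by a closed $1$-form $\beta$ on $U$, with compact support and values in $\Gamma_\R$. Up to sign, the Kodaira--Spencer class $\rho(b)\in H^1(S,\Theta_S)$ is represented by $\beta^{0,1}$, regarded as a form with values in vertical vector fields. For every holomorphic $2$-form $\sigma$, integration along the fibres gives
\[ \int_S(\rho(b)\contr\omega)\wedge\sigma=\pm\int_S(\rho(b)\contr\sigma)\wedge\omega=\pm\Big(\int_{S_c}\omega\Big)\int_U\langle\beta\wedge\iota_\sigma\rangle.\]
If $\sigma\ne0$, then by Lemma~\ref{lem.nonzero} and Poincar\'e duality the real part of this expression is non-zero for some $b$. Hence the $\R$-linear map
\[ V\to H^2(S,\Oh_S),\qquad b\mapsto\rho(b)\contr\omega,\]
is surjective.

Up to sign, this map is the derivative at $b=0$ of the $(0,2)$-component of $[\omega]$ on $S_b$. We apply the implicit function theorem. For every rational class $\kappa$ close to $[\omega]$, it gives a small $b\in V$ such that $\kappa$ has type $(1,1)$ on $S_b$. Since $\kappa^2>0$, the surface $S_b$ is projective.

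The manifold $X_b$ is K\"ahler, and the meromorphic map $X_b\dashrightarrow S_b$ has rationally connected general fibre. As in Lemma~\ref{lem.trichotomy}, it follows that $X_b$ is projective. We conclude by Lemmas~\ref{lem.same} and~\ref{lem.projective}.
\end{proof}

\bigskip
\section{Algebraicity of the Kuranishi space}\label{sec.end}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
By Lemma~\ref{lem.trichotomy}, the manifold $X$ and each of its small deformations fall into one of the three cases listed there. In these cases every pair is twistable, by Lemma~\ref{lem.projective}, Proposition~\ref{prop.zero} and Proposition~\ref{prop.one}, respectively. Proposition~\ref{prop.reduction} then gives (1).

By Lemma~\ref{lem.algebraic}, the Kuranishi space is formally isomorphic to a germ of a scheme of finite type over $\C$. Formally isomorphic analytic germs are isomorphic, by Artin's approximation theorem \cite{Artin68}, and this gives (2).
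\end{proof}

\end{document}
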